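\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathptmx}

\title[Accumulation of minimal log discrepancies]{Accumulation points of minimal log discrepancies of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\agl}[1]{\langle{#1}\rangle}
\newcommand{\one}{\mathbf{1}}
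\renewcommand{\theenumi}{\roman{enumi}}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\begin{abstract}
We determine the accumulation points of minimal log discrepancies in dimension $3$. For standard coefficients, and more generally for a set of coefficients which is stable under adjunction and accumulates only at $1$, they are exactly the minimal log discrepancies in dimension $2$. The proof includes the ACC for minimal log discrepancies of arbitrary $3$-folds, and gives analogous results on abelian quotient singularities of any dimension.
\end{abstract}

\maketitle

\section{Introduction}
Shokurov \cite{Sh04} showed that the termination of flips is governed by the behaviour of minimal log discrepancies. Their values in a fixed dimension are expected to accumulate only from above, and only to values which occur in a smaller dimension.

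For $I\subset[0,1]$, let $\cM_d(I)$ be the set of $\mld_P(X,\Delta)$ for the germs $P\in(X,\Delta)$ of lc pairs of dimension $d$ at closed points, with all non-zero coefficients of $\Delta$ in $I$. We put $\cM_0(I)=\{0\}$. Adjunction enlarges $I$ to the set
\begin{align*}
D(I):=\Bigl\{1-\frac{1-b}{n}\Bigm|n\in\bZ_{>0},\ \textrm{$b\le1$ a finite sum of elements of $I\cup\{0,1\}$}\Bigr\}.
\end{align*}
We abbreviate the ascending and descending chain conditions to ACC and DCC.

\begin{conjecture}\label{cnj:main}
Fix $d\ge1$.
\begin{enumerate}
\item\label{itm:acc}
Let $I\subset(0,\infty)$ and $J\subset[0,\infty)$ be DCC sets. Consider the germs $P\in(X,\Delta,\fa)$ of triplets of dimension $d$ whose coefficients and exponents at $P$ lie in $I$ and whose minimal log discrepancies lie in $J$. Then only finitely many elements of $I$ and of $J$ occur.
\item\label{itm:accum}
Suppose that $I=D(I)$ and that $1$ is the only accumulation point of $I$. Then the set of accumulation points of $\cM_d(I)$ is $\cM_{d-1}(I)$.
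\end{enumerate}
\end{conjecture}

Part (\ref{itm:acc}) is the ACC conjecture of Shokurov and McKernan, in the form of \cite[Conjecture 4.4]{K15}. Part (\ref{itm:accum}) is the counterpart of the description \cite[Theorem 1.11]{HMX14} of the accumulation points of log canonical thresholds. Its hypothesis holds for $I=D(I_0)$ with $I_0$ finite (cf.\ \cite{MP04}), in particular for the set $\Phi=D(\emptyset)$ of standard coefficients.

Kawakita \cite[Theorem 1.3]{K15} proved (\ref{itm:acc}) for non-singular $3$-folds when $J\subset(1,3]$. He later removed the restriction on $J$ \cite{K23} and obtained the ACC on any fixed $3$-fold \cite{K24}. Chen and Lin \cite{CL26} treat bounded $3$-folds. For varying singularities, the ACC was proved for surfaces by Alexeev \cite{Al93}, and for $3$-folds in the range above $1-\varepsilon$ by Han, Liu and Luo \cite{HLL22}. Less is known about (\ref{itm:accum}). Borisov \cite{Bo97} and Ambro \cite{Am06} studied the toric case. For $3$-folds without boundary, Liu and Luo \cite{LL22}, following Jiang \cite{Ji21}, found that the largest accumulation point below $1$ is $5/6$. Our purpose is to find all the accumulation points in dimension $3$.

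\begin{theorem}\label{thm:main}
Both parts of Conjecture \textup{\ref{cnj:main}} hold for $d\le3$.
\end{theorem}

A boundary appears in the limit even when the $3$-folds have none.

\begin{corollary}\label{cor:main}
The set of accumulation points of $\cM_3(\emptyset)$ is $\cM_2(\Phi)\setminus\{2\}$. Each of them is already an accumulation point for cyclic quotient singularities of dimension $3$.
\end{corollary}

We reduce Theorem \ref{thm:main} to pairs on quotient singularities of dimension $4$, and these can be handled in any dimension. Let $\cQ_N(I)$ be the set of minimal log discrepancies of the quotients of lc germs $Q\in(A,\sum_jr_jB_j)$ by finite abelian groups, where $A$ is non-singular of dimension $N$, the $B_j$ are invariant effective divisors and $r_j\in I$.

\begin{theorem}\label{thm:quotient}
If $I\subset(0,\infty)$ satisfies the DCC, then $\cQ_N(I)$ satisfies the ACC. If $I$ is finite, then every non-zero accumulation point of $\cQ_N(I)$ belongs to $\cQ_{N'}(I)$ for some $N'<N$.
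\end{theorem}

The proof has two steps. We first bound the orders of contact needed to compute the minimal log discrepancy by arcs, independently of the group (Theorem \ref{thm:bound}). For the trivial group, this is the boundedness on non-singular varieties conjectured in \cite{MN18}. We then pass to a generic limit in the sense of de Fernex and Musta\c{t}\u{a} \cite{dFM09}, while the groups converge to a compact group as in the toric arguments of Lawrence \cite{La91} and Borisov \cite{Bo97}. If the minimal log discrepancies are not eventually constant, then the limit is homogeneous under a torus, and the limit value is computed at a centre which the torus moves. A transversal slice to this centre gives the pair of smaller dimension.

We do not prove Conjecture \ref{cnj:main} for $d\ge4$. Our reduction needs the fact that Gorenstein terminal singularities are hypersurfaces, which fails from dimension $4$ on.

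Section \ref{sec:singularities} fixes the notation. Section \ref{sec:bound} contains the bound on orders of contact, and Section \ref{sec:quotient} the proof of Theorem \ref{thm:quotient}. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{sec:threefold}.

The ground field $k$ is algebraically closed of characteristic zero. By spreading out log resolutions, the sets above do not depend on $k$, so we assume that $k\supset\bC$.

\section{Singularities}\label{sec:singularities}
Our references for the terminology are \cite{Kl13} and \cite{KM98}. A \textit{triplet} $(X,\Delta,\fa)$ is a pair $(X,\Delta)$, with $\Delta$ effective, together with a formal product $\fa=\prod_j\fa_j^{r_j}$ of ideals with positive real exponents. Its coefficients and exponents \textit{at} $P$ are those of the components through $P$ and of the ideals non-trivial at $P$. We write $a_E$ for the log discrepancy of a divisor $E$ over $X$, and $\mld_\eta$ for the infimum of $a_E$ over the $E$ whose centre has generic point $\eta$. Germs are taken at closed points, and $\bN$ contains $0$.

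The following facts are read off from a log resolution (cf.\ \cite{Am99}). Let $\eta$ be the generic point of a subvariety $Z$ of an lc pair. Then $\mld_P=\mld_\eta+\dim Z$ for a general closed point $P\in Z$. If one cuts the pair by $\dim Z$ general members of a free linear system which embeds $Z$, then the resulting pair has minimal log discrepancy $\mld_\eta$ at its points on $Z$. We call this \textit{slicing}. Taking the product with $(\bA^1,b\cdot0)$ adds $1-b$ to the minimal log discrepancy. In particular $\cM_{d-1}(I)\subset\cM_d(I)$ if $1\in I$.

Let a finite group $G$ act on a pair $(Y,B)$, with quotient map $\pi\colon Y\to Y/G$. The \textit{quotient} $(Y/G,\Delta)$ is defined by $K_Y+B=\pi^*(K_{Y/G}+\Delta)$. If a divisor $F$ over $Y$ lies above a divisor $E$ over $Y/G$ with ramification index $n_F$, then
\begin{align}\label{eqn:quotient}
a_E(Y/G,\Delta)=a_F(Y,B)/n_F.
\end{align}
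For a fixed point $Q$, we set $\mld_Q^G(Y,B):=\mld_{\pi(Q)}(Y/G,\Delta)$. If $(Y,B)$ is lc and $B=\sum_jr_jB_j$ with effective integral divisors $B_j$ and $r_j\in I\cup\{1\}$, then $\Delta$ has coefficients in $D(I)$ by (\ref{eqn:quotient}). The set $D(I)$ satisfies the DCC whenever $I$ does.

We record a well-known case of precise inversion of adjunction.

\begin{lemma}\label{lem:adjunction}
Let $P\in(X,T+\Delta)$ be an lc germ of dimension $d\ge2$ with coefficients in $I=D(I)$. Suppose that $X$ is klt and that $T$ is a reduced $\bQ$-Cartier divisor through $P$. If $m=\mld_P(X,T+\Delta)$ is less than $1$, then $m\in\cM_{d-1}(I)$.
\end{lemma}

\begin{proof}
The different on the normalisation $T^\nu$ has coefficients in $I$, and by adjunction its minimal log discrepancy at each point over $P$ is at least $m$. Let $E$ compute $m$. Applying \cite[Corollary 1.4.3]{BCHM10} to the klt pair $(X,(1-\varepsilon)(T+\Delta))$, we obtain a $\bQ$-factorial model $X'\to X$ whose only exceptional divisor is $E$. The pull-back of $T$ is $T'+cE$ with $T'$ the strict transform and $c>0$. Some curve in $E$ is negative on $E$, hence positive on $T'$. Thus $E$ meets $T'$, necessarily in codimension $2$. Along a divisor of $T'^\nu$ over $E\cap T'$, the different has coefficient $1$ or $1-(1-b)/n$ with $b\ge1-m$ \cite[Chapter 16]{Kl92}. This divisor lies over $P$ and has log discrepancy at most $m$.
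\end{proof}

\section{A boundedness theorem for contact loci}\label{sec:bound}
We write $O=k[[t]]$ and $O_l=O/t^lO$. A \textit{closed cylinder} in $O^N$ is the inverse image of a closed subset of the affine space $O_l^N$ for some $l$. Its components and codimension are those of that subset. The empty set has codimension $+\infty$.

\begin{theorem}\label{thm:bound}
Fix $N$, $e$, a real number $b_0\ge0$ and a bounded DCC set $I\subset(0,\infty)$. There exists $l$ with the following property. Let $F_1,\ldots,F_e\in k[y_1,\ldots,y_N][[t]]$, $r\in I^e$ and $b\le b_0$. For $q\in\bN^e$, set
\begin{align*}
\Cont(q)=\{y\in O^N\mid\ord_tF_j(y)\ge q_j\ \textrm{for all $j$}\}.
\end{align*}
If the inequality $\codim\Cont(q)-r\cdot q\le-b$ holds for some $q$, then it holds for some $q$ with all $q_j\le l$.
\end{theorem}

\subsection{Parametrisations}
By a \textit{parametrisation of order} $n$, we mean a map $U(O)\to O^N$ given by $N$ functions on a smooth formal $O$-scheme $U$ of finite type and relative dimension $N$, whose Jacobian determinant has order $n$ at every $O$-point.

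\begin{lemma}\label{lem:jacobian}
\begin{enumerate}
\item\label{itm:image}
For a parametrisation of order $n$ and $l>n$, the image in $O_l^N$ of every irreducible component of $U(O_l)$ has codimension $n$.
\item\label{itm:cover}
Suppose that a closed cylinder of codimension $n<+\infty$ is covered by the zero set of a non-zero $h\in k[y][[t]]$ and the images of countably many parametrisations. Then one of them has order at most $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $U(O_l)$ is smooth of dimension $Nl$. The differential of the map to $O_l^N$ is the Jacobian matrix acting on $O_l^N$, whose cokernel has length $n$. Generic smoothness gives (\ref{itm:image}).

In (\ref{itm:cover}), let $C$ be a component of codimension $n$. It contains a ball, on which $h$ is not identically zero. So the zero set of $h$ lies in a closed cylinder not containing $C$. If all the orders exceed $n$, then by (\ref{itm:image}) so does each image. These cylinders are defined over a countable subfield of $k$, and a point of $C$ generic over that subfield avoids all of them.
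\end{proof}

\subsection{Polynomials of bounded degree}
Let $P_1,\ldots,P_e\in O[z_1,\ldots,z_N]$ have degree less than $D$. We say that $(s,q)\in\bN\times\bN^e$ is \textit{admissible} if all $q_j\le Ds$, and then set
\begin{align*}
\varepsilon_P(s,q):=\codim\{y\in O^N\mid\ord_tP_j(t^sy)\ge q_j\ \textrm{for all $j$}\}.
\end{align*}

\begin{proposition}\label{prp:polynomial}
Fix $N$, $e$, $I$ as in Theorem \textup{\ref{thm:bound}}, and $D\ge1$. There exists an integer $c_D\ge1$ such that for all $P$ as above, $r\in I^e$, $d\in\{0,\ldots,N\}$ and $b\ge0$, if
\begin{align}\label{eqn:polynomial}
ds+\varepsilon_P(s,q)-r\cdot q\le-b
\end{align}
holds for an admissible $(s,q)$, then it holds for an admissible $(s,q)$ with $s\le c_D(1+b)$.
\end{proposition}

We use weak toroidalisation \cite[Theorem 1.1]{ADK13}. Given a dominant morphism $V\to T$ of varieties and a proper closed subset $Z$ of $V$, it provides projective birational morphisms $W\to V$ and $S\to T$ from non-singular varieties, with simple normal crossing divisors $\partial W$ and $\partial S$, such that the induced map $W\to S$ is a toroidal morphism, $\partial W$ contains the inverse image of $Z$, and $W\setminus\partial W\to V$ is an open immersion.

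\begin{proof}
\textit{Step 1.}
Let $T$ be the affine space with coordinates $\tau$ and $c_{j\alpha}$ for $1\le j\le e$ and $|\alpha|<D$. On $\bA^N\times T$, consider the ideals
\begin{align*}
\fb_j=\Bigl(\sum_\alpha c_{j\alpha}\tau^{|\alpha|}y^\alpha,\ \tau^D\Bigr).
\end{align*}
For a closed subvariety $T'$ of $T$ not contained in $\{\tau=0\}$, blow up the product of the $\fb_j$ on $\bA^N\times T'$, and toroidalise the projection to $T'$ with $Z=\{\tau=0\}$. We obtain $W\to S$. Choose a dense open subset $T^\circ$ of $T'$ which lies in the image of $W\setminus\partial W$ and over which $S\to T'$ is an isomorphism. By noetherian induction, finitely many such $T^\circ$ cover $T\setminus\{\tau=0\}$. We fix them once and for all.

Let $E_1,\ldots,E_\rho$ be the components of $\partial W$. The logarithmic differential of $W\to S$ is surjective at every point, so the sheaf $\Omega_{W/S}(\log)$ is locally free of rank $N$. It is generated by $dy_1,\ldots,dy_N$ outside $\partial W$. Hence the section $dy_1\wedge\cdots\wedge dy_N$ of its determinant, the function $\tau$ and the ideals $\fb_j\cO_W$ define effective divisors supported in $\partial W$. Their orders along an arc with contact vector $w=(\ord_tE_i)_i\in\bN^\rho$ are linear forms in $w$. We denote them by $n(w)$, $s(w)$ and $q_j(w)$ respectively. Note that $(s(w),q(w))$ is admissible.

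\textit{Step 2.}
We claim that for $\beta\in S(O)$ and $w\in\bN^\rho$, the coordinates $y$ of the arcs on $W$ over $\beta$ with contact vector $w$ are given by finitely many parametrisations of order $n(w)$.

Work on an open set on which each $E_i$ has an equation $z_i$. The arcs with contact vector $w$ are the $O$-points of the formal scheme $W_w$ defined in $W\times\bG_m^\rho$ over $O$ by $z_i=t^{w_i}u_i$. It is smooth over $O$, and its cotangent sheaf is the pull-back of $\Omega_W(\log\partial W)$ via $dz_i/z_i=du_i/u_i$. A local equation of a component of $\partial S$ is a monomial in the $z_i$ up to a unit. Hence $W_w$ maps to the formal scheme constructed in the same way from $S$. This morphism is smooth, because its differential is the logarithmic differential of $W\to S$. The fibre over $\beta$ is the required parametrisation.

\textit{Step 3.}
Suppose (\ref{eqn:polynomial}). The coefficients of $P$ together with $\tau=t^s$ define an arc on $T$. Its generic point lies in one of the $T^\circ$, and it lifts to an arc $\beta$ on the corresponding $S$. Every $y\in O^N$ outside the zero set of some non-zero polynomial lifts to an arc on $W$ over $\beta$ which is not contained in $\partial W$. By Step 2 and Lemma \ref{lem:jacobian}(\ref{itm:cover}), there exists such an arc $\omega$ whose contact vector $w$ satisfies $s(w)=s$, $q_j(w)\ge q_j$ and $n(w)\le\varepsilon_P(s,q)$. Thus $\ell(w)\le-b$ for the linear form
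\begin{align*}
\ell(w)=ds(w)+n(w)-r\cdot q(w)=\sum_i\ell_iw_i.
\end{align*}
Since $I$ is bounded and satisfies the DCC, there exists $c_0$, independent of $r$, $d$ and $T^\circ$, such that $|\ell_i|\le c_0$ and such that $\ell_i<0$ implies $\ell_i\le-1/c_0$.

Take a minimal $w'$ among the vectors in $\bN^\rho$ which are at most $w$ in each entry, have the same support as $w$, and satisfy $\ell(w')\le-b$. If $w'_i\ge2$, then $\ell(w')-\ell_i>-b$ by minimality, so $\ell_i<0$ and $\ell(w')>-b-c_0$. It follows that
\begin{align*}
\sum_{w'_i\ge2}w'_i\le c_0(b+c_0+\rho c_0).
\end{align*}
Hence $s':=s(w')\le c_D(1+b)$ for a suitable constant $c_D$. Set $q':=q(w')$. It remains to prove that $\varepsilon_P(s',q')\le n(w')$.

\textit{Step 4.}
Take formal coordinates on $W$ at the centre of $\omega$ which include the $z_i$ with $w_i>0$. Adding $\sigma t^{w'_i}$ to these coordinates of $\omega$, we obtain a $k[\sigma][[t]]$-point $\omega_\sigma$ of $W$ with $\omega_0=\omega$. For general $\sigma\in k$, its contact vector is $w'$. Its image in $\bA^N\times T$ consists of a point $y_\sigma$, the coefficients of polynomials $P_{j\sigma}$ with $P_{j0}=P_j$, and $\tau=t^{s'}u_\sigma$. Here $u_\sigma\in k[\sigma][[t]]$ is a unit for general $\sigma$. For large $l$, consider the closed subset
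\begin{align*}
\{(\sigma,y)\in\bA^1\times O_l^N\mid\ord_tP_{j\sigma}(t^{s'}y)\ge q'_j\ \textrm{for all $j$}\}
\end{align*}
with the section $\sigma\mapsto u_\sigma y_\sigma$. For general $\sigma$, apply Step 2 to $w'$ and the image of $\omega_\sigma$ on $S$. By Lemma \ref{lem:jacobian}(\ref{itm:image}), the fibre over $\sigma$ has dimension at least $Nl-n(w')$ at the section. By the upper semi-continuity of fibre dimension, so does the fibre over $\sigma=0$.
\end{proof}

\subsection{Reduction to bounded degree}
\begin{proof}[Proof of Theorem \textup{\ref{thm:bound}}]
Take $q$ satisfying the inequality with $M=\max_jq_j$ minimal. We may assume that $M>0$, and then $b>0$. Let $C$ be a component of $\Cont(q)$ of least codimension $n$.

Regard $C$ as a subvariety of $O_M^N$. Its tangent space at a general point is an $O$-submodule. Indeed, a tangent vector is the derivative of a formal curve $\gamma(\epsilon)\in O_M[[\epsilon]]^N$ in $C$. The formal curve $\gamma(t\epsilon)$ satisfies the same equations and has the same origin, so it lies in $C$, and its derivative is $t\gamma'(0)$. Write the quotient of $O_M^N$ by this submodule as $\bigoplus_{i=1}^NO/t^{\nu_i}O$. Let $\kappa(s)$ be the codimension of the image of the cylinder $C$ in $O_s^N$. Generic smoothness gives
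\begin{align*}
\kappa(s)=\sum_i\min\{\nu_i,s\}.
\end{align*}

Let $D\ge1$ be an integer, and set
\begin{align*}
s=\lceil M/D\rceil,\qquad d=\#\{i\mid\nu_i\ge s\},\qquad\kappa_D=\sum_{\nu_i<M/D}\nu_i.
\end{align*}
Then $\kappa(s')\le\kappa_D+ds'$ for every $s'$, with equality for $s'=s$. For $\gamma\in C$, let $P^\gamma_j$ be the part of degree less than $D$ in the Taylor expansion of $F_j(\gamma+z)$. For admissible $(s',q')$, the number $\varepsilon_{P^\gamma}(s',q')$ is the codimension of $\Cont(q')\cap(\gamma+t^{s'}O^N)$ in the ball $\gamma+t^{s'}O^N$. In particular $\varepsilon_{P^\gamma}(s,q)\le n-\kappa(s)$, whence
\begin{align*}
ds+\varepsilon_{P^\gamma}(s,q)-r\cdot q\le-(b+\kappa_D).
\end{align*}
By Proposition \ref{prp:polynomial}, the same inequality holds for an admissible $(s',q')$ with $s'\le c_D(1+b_0+\kappa_D)$. There are finitely many choices, so one $(s',q')$ works for a dense set of $\gamma\in C$. Adding the codimensions of the base and of the fibre, we obtain
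\begin{align*}
\codim\Cont(q')\le\kappa(s')+(r\cdot q'-b-\kappa_D-ds')\le r\cdot q'-b.
\end{align*}
By the minimality of $M$,
\begin{align}\label{eqn:M}
M\le Dc_D(1+b_0+\kappa_D)\qquad\textrm{for every $D$}.
\end{align}

Define $D_0=1$ and $D_{a+1}=2ND_ac_{D_a}$. One of the $N+1$ disjoint intervals $[M/D_{a+1},M/D_a)$ for $0\le a\le N$ contains no $\nu_i$. For this $a$, we have $\kappa_{D_a}\le NM/D_{a+1}$, and (\ref{eqn:M}) gives $M\le2D_ac_{D_a}(1+b_0)\le D_{N+1}(1+b_0)$.
\end{proof}

\section{Quotient singularities}\label{sec:quotient}
\subsection{Twisted arcs}
Let $f=(f_1,\ldots,f_e)$ be a tuple of formal power series $f_j=\sum_\alpha c_{j\alpha}x^\alpha$ in $x_1,\ldots,x_N$, with exponents $r\in\bR_{>0}^e$. For $\xi=(\theta,p)\in\bR^N\times\bR^e$, set $h_{j\alpha}(\xi)=\agl{\alpha,\theta}-p_j$. Let $H(f)$ be the group of $\xi$ such that $h_{j\alpha}(\xi)\in\bZ$ whenever $c_{j\alpha}\ne0$. Suppose that only finitely many of these integers are negative. This is the case if all entries of $\theta$ are positive, which we write as $\theta>0$. We define
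\begin{align*}
\Cont_f(\xi)&:=\Bigl\{y\in O^N\Bigm|\sum_{h_{j\alpha}(\xi)<0}c_{j\alpha}t^{h_{j\alpha}(\xi)}y^\alpha\in O\ \textrm{for all $j$}\Bigr\},\\
v_f(\xi)&:=|\theta|-r\cdot p+\codim\Cont_f(\xi),
\end{align*}
where $|\theta|=\sum_i\theta_i$. For rational $\theta>0$, this cylinder parametrises the \textit{twisted arcs} $x_i=t^{\theta_i}y_i$ along which each $f_j$ has order at least $p_j$.

Let $G$ be a finite diagonal group under which the $f_j$ are semi-invariant, and let $\Lambda_G$ be the lattice of $\theta$ such that $\exp(2\pi\sqrt{-1}\theta)\in G$. We set
\begin{align*}
\mu(G,f):=\inf\{v_f(\xi)\mid\xi=(\theta,p)\in H(f),\ \theta\in\Lambda_G,\ \theta>0\}.
\end{align*}
Adding $1$ to $\theta_i$ amounts to restricting the cylinder to $y_i(0)=0$, and does not decrease $v_f$. So it suffices to consider $\theta\in(0,1]^N$. An $f_j$ which is a unit may be discarded without changing $\mu(G,f)$.

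\begin{lemma}\label{lem:finite}
Suppose that the $f_j$ are non-zero and that the $r_j$ lie in a bounded DCC set $I$. There exists $l$, depending only on $N$, $e$ and $I$, such that $\mu(G,f)\ge0$ if and only if $v_f\ge0$ on the finite set of $(\theta,p)\in H(f)$ with $\theta\in\Lambda_G\cap(0,1]^N$ and $p\in[0,l]^e$. In this case, $\mu(G,f)$ is attained on that set.
\end{lemma}

\begin{proof}
Take $\xi=(\theta,p)$ with $\theta\in\Lambda_G\cap(0,1]^N$, and set $a=\max\{v_f(\xi),-1\}$. Write $f_j(t^\theta y)=t^{c_j}F_j(y)$ with $c_j\in[0,1)$ and $F_j\in k[y][[t]]$. Raising the negative $p_j$ to $c_j$, we may assume that $p=c+q$ with $q\in\bN^e$. Theorem \ref{thm:bound} with $b=|\theta|-r\cdot c-a\le N+1$ provides a bounded $p'$ such that $v_f(\theta,p')\le a$.
\end{proof}

\begin{lemma}\label{lem:change}
Suppose that all $f_j(0)=0$. Let $\xi=(\theta,p)$ and $\xi'=(\theta',p')$ be rational points in $H(f)$ with $\theta>0$.
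\begin{enumerate}
\item\label{itm:raise}
Adding $1$ to $p_j$ increases $\codim\Cont_f(\xi)$ by at most $1$.
\item\label{itm:sector}
If $\theta'_i\ge\lambda\theta_i$ and $p'_j<\lambda p_j+1$ for all $i$, $j$ with some $\lambda\in(0,1]$, then $\codim\Cont_f(\xi')\le\codim\Cont_f(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescaling a root of $t$ defines a $\bG_m$-action on $\Cont_f(\xi)$ with positive weights. Hence every component contains $y=0$. The cylinder in (\ref{itm:raise}) is cut out by one more equation, which $y=0$ satisfies.

In (\ref{itm:sector}), the integers $h=h_{j\alpha}(\xi)$ and $h'=h_{j\alpha}(\xi')$ attached to a monomial in $f_j$ satisfy $h'>\lambda h-1$, so $h'\ge\min\{h,0\}$. For $\sigma\in k$, consider the cylinder defined by
\begin{align*}
\sum_{h<0}c_{j\alpha}(t+\sigma)^{h'-h}t^hy^\alpha\in O\qquad\textrm{for all $j$}.
\end{align*}
For $\sigma=0$, it is $\Cont_f(\xi')$. For $\sigma\ne0$, the unit $t+\sigma$ has roots in $O$, and the change of variables $y_i\mapsto(t+\sigma)^{\theta'_i-\theta_i}y_i$ identifies the cylinder with $\Cont_f(\xi)$. Apply the upper semi-continuity of fibre dimension along the section $y=0$.
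\end{proof}

The next formulae go back to Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY03} for the trivial group. For quotients, they are due in essence to Denef and Loeser \cite{DL02} and to Nakamura and Shibata \cite{NS23}. We include a proof since our groups may contain reflections.

\begin{proposition}\label{prp:formula}
Let a finite abelian group $G$ act on a non-singular germ $Q\in A$ with semi-invariant parameters $x_1,\ldots,x_N$. Let $f_1,\ldots,f_e$ be non-zero semi-invariant functions vanishing at $Q$, and set $B=\sum_jr_j\dv f_j$.
\begin{enumerate}
\item\label{itm:ambient}
$\mu(G,f)=\mld_Q^G(A,B)$.
\item\label{itm:hypersurface}
Suppose that $r_1=1$, that $Y=\dv f_1$ is klt of positive dimension and is not a component of $B-Y$, and that $(Y,B_Y)$ is lc for $B_Y=(B-Y)|_Y$. Then $\mu(G,f)=\mld_Q^G(Y,B_Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take an equivariant log resolution $W\to A$ of $B$ and the maximal ideal, with simple normal crossing divisor $\partial W$. We may assume that each element of $G$ either preserves a given component of $\partial W$ or moves it off itself.

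Let $g\in G$ correspond to $\theta\in(0,1]^N$. A \textit{chart} consists of a $g$-stable affine open subset of $W$, \'etale coordinates $z_1,\ldots,z_N$ on it, and a vector $w\in\bQ_{\ge0}^N$ such that (a) $g$ acts on $z_i$ by $\exp(2\pi\sqrt{-1}w_i)$, (b) each component of $\partial W$ meeting the open set is defined there by some $z_i$ with $w_i>0$, and (c) the locus defined by all the $z_i$ with $w_i>0$ is non-empty, lies over $Q$ and is pointwise fixed by $g$. Let $k_i$ and $a_i$ be the log discrepancies of $\{z_i=0\}$ for $A$ and for $(A,B)$ respectively. We write $w(\cdot)$ for the monomial valuation with weights $w$.

Substitute $z_i=t^{w_i}u_i$, where $u_i$ is required to be a unit if $z_i$ defines a component of $\partial W$. The functions $y_i=t^{-\theta_i}x_i$ then involve only non-negative integral powers of $t$. They define a parametrisation of order $\sum_ik_iw_i-|\theta|$, along which $f_j$ has order $w(f_j)$. By Lemma \ref{lem:jacobian}(\ref{itm:image}),
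\begin{align}\label{eqn:upper}
\mu(G,f)\le\sum_ia_iw_i\qquad\textrm{for every chart}.
\end{align}
Conversely, every twisted arc not contained in the image of $\partial W$ lifts equivariantly to $W$, and countably many charts suffice for all these lifts. By Lemma \ref{lem:jacobian}(\ref{itm:cover}), for each $\xi=(\theta,p)\in H(f)$ there exists a chart with
\begin{align}\label{eqn:lower}
\sum_ik_iw_i\le|\theta|+\codim\Cont_f(\xi),\qquad w(f_j)\ge p_j.
\end{align}
In particular $\sum_ia_iw_i\le v_f(\xi)$.

(\ref{itm:ambient})\
A divisor $F$ with centre $Q$ may be assumed to appear on $W$. A suitable generator of its inertia group gives a chart at its general point with $w=(1/n_F,0,\ldots,0)$. Thus $\mu(G,f)\le\mld_Q^G(A,B)$ by (\ref{eqn:quotient}) and (\ref{eqn:upper}). For the converse, we may assume that $(A,B)$ is lc. The valuation of a chart takes integral values on invariant functions. So it restricts to $c\ord_E$ for an integer $c\ge1$ and a divisor $E$ over $A/G$, and $ca_E=\sum_ia_iw_i$. Now (\ref{eqn:lower}) gives $\mld_Q^G(A,B)\le v_f(\xi)$.

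(\ref{itm:hypersurface})\
A divisor $F$ over $Y$ with centre $Q$ may be assumed to be a component of $\{z_1=z_2=0\}$, where $z_2$ defines the strict transform $Y_W$ of $Y$ and $z_1$ another component of $\partial W$. We obtain a chart with $w=(1/n_F,w_2,0,\ldots,0)$. Since $a_1=a_F(Y,B_Y)$ and $a_2=0$, (\ref{eqn:upper}) gives $\mu(G,f)\le\mld_Q^G(Y,B_Y)$.

Conversely, take any $\xi$. By Lemma \ref{lem:change}(\ref{itm:raise}), we may make $p_1$ arbitrarily large without increasing $v_f(\xi)$. A chart in (\ref{eqn:lower}) satisfies
\begin{align*}
\sum_i(k_i-\ord_{\{z_i=0\}}f_1)w_i\le v_f(\xi)+\sum_{j\ge2}r_jp_j.
\end{align*}
The pair $(A,Y)$ is plt \cite[Theorem 5.50]{KM98}, so the coefficients on the left are positive integers, except that of $Y_W$ which is zero. Hence the weights other than that of $Y_W$ remain bounded. As $w(f_1)\ge p_1$, the divisor $Y_W$ appears in the chart when $p_1$ is large. The other weights define a monomial valuation on $Y_W$ with centre $Q$, whose log discrepancy for $(Y,B_Y)$ is $\sum_ia_iw_i\le v_f(\xi)$. It is integral on invariant functions, and we conclude as in (\ref{itm:ambient}).
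\end{proof}

\subsection{The limit}
In this subsection, the index $i$ runs over a sequence, and the coordinates are indexed by $a$.

\begin{theorem}\label{thm:limit}
Fix $N$ and $e$. Consider a sequence of finite diagonal groups $G_i$ and of tuples $f_i=(f_{ij})_j$ of non-zero semi-invariant series without constant terms, with exponents $r_i=(r_{ij})_j$. Suppose that $r_{ij}$ is non-decreasing in $i$ with finite limit $r_j$, and that $\mu_i=\mu(G_i,f_i)\ge0$ converges to $\mu$.
\begin{enumerate}
\item\label{itm:above}
$\mu_i\ge\mu$ for infinitely many $i$.
\item\label{itm:drop}
Suppose that $r_i=r$ and $\mu_i>\mu>0$ for all $i$. Then $\mu=\mld_Q^\Gamma(A,\sum_jr_jB_j)$ for a non-singular germ $Q\in A$ of dimension less than $N$, a finite cyclic group $\Gamma$ and invariant effective divisors $B_j$. Moreover $B_j$ passes through $Q$ whenever $r_j=1$.
\end{enumerate}
\end{theorem}

By Lemma \ref{lem:finite}, $\mu_i$ is attained at a rational point $\xi_i=(\theta_i,p_i)$ in a fixed bounded set, with $\theta_i>0$ and all $p_{ij}\ge0$. By Lemma \ref{lem:change}(\ref{itm:raise}), we may assume that $p_{ij}\ge1$ whenever $r_{ij}=1$. Passing to a subsequence, we assume that $\xi_i$ converges to $\xi=(\theta,p)$ and that $n=\codim\Cont_{f_i}(\xi_i)$ is constant. For the linear form $L(\theta,p)=|\theta|-r\cdot p$, we have
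\begin{align}\label{eqn:values}
\mu_i=n+L(\xi_i)+(r-r_i)\cdot p_i,\qquad\mu=n+L(\xi).
\end{align}
Set $H_i=\bZ\xi_i+\bZ^{N+e}\subset H(f_i)$.

\begin{lemma}[cf.\ \cite{La91}]\label{lem:group}
After passing to a subsequence, there exists a closed subgroup $H$ of $\bR^{N+e}$ containing all the $H_i$, such that every point of $H$ is the limit of a sequence of points $\xi'_i\in H_i$.
\end{lemma}

\begin{proof}
By a diagonal argument, we may assume for each $\chi\in\bZ^{N+e}$ that $\agl{\chi,\xi_i}$ is an integer either for all large $i$ or for no large $i$. The $\chi$ of the first kind form a finitely generated group. Let $H$ consist of the points which pair integrally with them. It contains $H_i$ for large $i$. The Fourier coefficients of the Haar probability measure on $H_i/\bZ^{N+e}$ converge to those of the one on $H/\bZ^{N+e}$. So the measures converge weakly, which proves the last assertion.
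\end{proof}

The identity component $H^0$ is a rational linear subspace. Discarding finitely many terms, we assume that all $\xi_i$ lie in $\xi+H^0$. Fix a non-principal ultrafilter on the indices, and let $K$ be the corresponding ultrapower of $k$. The \textit{generic limit} $g_j\in K[[x_1,\ldots,x_N]]$ is the series whose coefficients are the classes of those of the $f_{ij}$. We give $g=(g_j)_j$ the exponents $r$. If $x^\alpha$ appears in $g_j$, then $h_{j\alpha}(\xi_i)\in\bZ$ for infinitely many $i$. Therefore $H\subset H(g)$. In particular, $\Cont_g(\xi')$ does not change when $\xi'\in H$ is translated by $H^0$.

\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item\label{itm:limit_lower}
$v_g(\xi')\ge\mu$ for every $\xi'=(\theta',p')\in H$ with $\theta'>0$. In particular, the $g_j$ are non-zero.
\item\label{itm:limit_min}
$\codim\Cont_g(\xi)=n$, and $\xi$ minimises $L$ on the rational polyhedron $\Pi=\{(\theta',p')\in\xi+H^0\mid\textrm{all $\theta'_a\ge0$}\}$.
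\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{itm:limit_lower})\
Take $\xi'_i\in H_i$ converging to $\xi'$. Since $\theta'>0$, the $\alpha$ with $h_{j\alpha}(\xi'_i)<0$ lie in a fixed finite set for large $i$. For those appearing in $g_j$, the integer $h_{j\alpha}(\xi'_i)$ is eventually equal to $h_{j\alpha}(\xi')$. The dimension of the zero set of polynomials of bounded degree is a constructible function of their coefficients. Hence
\begin{align}\label{eqn:Los}
\codim\Cont_g(\xi')=\codim\Cont_{f_i}(\xi'_i)
\end{align}
for all $i$ in a member of the ultrafilter. Take the limit of the inequality $v_{f_i}(\xi'_i)\ge\mu_i$.

(\ref{itm:limit_min})\
Choose $\lambda\in(0,1)$ such that $p_j<\lambda p_j+1$ for all $j$. For a fixed large $i_0$, the point $\xi'=\xi_{i_0}$ satisfies $\theta'_a>\lambda\theta_a$ and $p'_j<\lambda p_j+1$ for all $a$, $j$. These inequalities are strict, so Lemma \ref{lem:change}(\ref{itm:sector}) applies to $\xi_i$ and $\xi'_i$ for large $i$. With (\ref{eqn:Los}), the constant value $n'$ of $\codim\Cont_g$ on $\xi+H^0$ is at most $n$. The points with $\theta'>0$ are dense in $\Pi$, so (\ref{itm:limit_lower}) gives $n'+L\ge\mu=n+L(\xi)$ on $\Pi$. Evaluating at $\xi$, we obtain $n'=n$ and the assertion.
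\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:limit}}]
Part (\ref{itm:above}) follows from (\ref{eqn:values}) and $L(\xi_i)\ge L(\xi)$. We prove (\ref{itm:drop}). By (\ref{eqn:values}), the assumption implies that $L$ is not identically zero on $H^0$.

\textit{Step 1.}
The minimum of $L$ on $\Pi$ is attained on a face, in which the rational points are dense. Moving $\xi$ slightly in this face, we may assume that $\xi$ is rational, while $v_g(\xi)=\mu$ and $p_j>0$ whenever $r_j=1$. Set $J=\{a\mid\theta_a=0\}$. Let $\bA^J\subset\bA_K^N$ be the subspace with coordinates $x_J=(x_a)_{a\in J}$, and let $\one_J\in\bZ^{N+e}$ be the vector with entry $1$ at each $a\in J$ and $0$ elsewhere.

The rational vector $\delta=\xi_1-\xi\in H^0$ has $\delta_a>0$ for all $a\in J$, and each $g_j$ is homogeneous for the weights $\delta_1,\ldots,\delta_N$. Hence
\begin{align*}
g_j\in K[x_J][[x_a\mid a\not\in J]].
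\end{align*}
In particular, $g$ has a Taylor expansion $g^b$ at every point $b\in\bA^J$. The cyclic group $\Gamma$ generated by $\exp(2\pi\sqrt{-1}\theta)$ fixes $\bA^J$ pointwise.

Let $\xi'=(\theta',p')\in\bZ\xi+\bZ^{N+e}$ satisfy $\theta'_a=0$ for $a\in J$ and $\theta'_a>0$ otherwise. Applying Lemma \ref{lem:limit}(\ref{itm:limit_lower}) to $\xi'+\epsilon\delta$ and letting $\epsilon$ tend to $0$, we obtain
\begin{align}\label{eqn:boundary}
v_g(\xi')\ge\mu.
\end{align}
The fibre of the map $\Cont_g(\xi')\to\bA^J$, $y\mapsto y_J(0)$, over $b$ is identified with $\Cont_{g^b}(\xi'+\one_J)$. The infimum defining $\mu(\Gamma,g^b)$ may be taken over the points $\xi'+\one_J$ of this form.

\textit{Step 2.}
Let $C$ be a component of $\Cont_g(\xi)$ of codimension $n$, and $Z$ the closure of its image in $\bA^J$. We claim that $z=\dim Z$ is positive. The $\bG_m$-action whose weights are a multiple of $\delta$ preserves $C$, and hence $Z$. If $Z$ were a point, it would be the origin, and $v_g(\xi+\one_J)\le\mu$. The first $N$ entries of $\xi+\one_J$ are positive, so this point can be moved slightly in a direction in $H^0$ along which $L$ decreases. This contradicts Lemma \ref{lem:limit}(\ref{itm:limit_lower}).

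For a very general $b\in Z$ and every $\xi'$ as in Step 1, counting the dimension of the part of $\Cont_g(\xi')$ over $Z$ gives $v_{g^b}(\xi'+\one_J)\ge v_g(\xi')+z$. The fibre of $C$ shows that equality holds for $\xi'=\xi$. By (\ref{eqn:boundary}),
\begin{align}\label{eqn:general}
\mu(\Gamma,g^b)=\mu+z.
\end{align}
Note also that $g_j$ vanishes on $Z$ whenever $p_j>0$.

\textit{Step 3.}
Truncate the $g_j$ modulo a high power of the ideal $(x_a\mid a\not\in J)$, to obtain non-zero semi-invariant polynomials. Let $B_j$ be their divisors on $\bA_K^N$. By Lemma \ref{lem:finite}, the truncation does not affect (\ref{eqn:general}). Hence $\mld_b^\Gamma(\bA_K^N,\sum_jr_jB_j)=\mu+z$ for very general $b\in Z$, by Proposition \ref{prp:formula}(\ref{itm:ambient}). This means that the quotient pair has minimal log discrepancy $\mu$ at the generic point of the image of $Z$. We have $z<N$ since $\mu>0$. Slice the quotient by $z$ general hyperplanes defined by polynomials of degree $1$ in the invariant coordinates $x_J$. We obtain the required germ, of dimension $N-z$. It is defined over $K$, and can be spread out and specialised to $k$.
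\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:quotient}}]
Take a strictly monotone sequence in $\cQ_N(I)\subset[0,N]$, and discard the $B_j$ not passing through $Q$. Log canonicity gives $\sum_jr_j\le N$. So on a subsequence, the number of the $B_j$ is constant and each exponent is non-decreasing, and even constant if $I$ is finite. Apply Proposition \ref{prp:formula}(\ref{itm:ambient}) and Theorem \ref{thm:limit}.
\end{proof}

\section{The threefold case}\label{sec:threefold}
\subsection{Reduction to hypersurfaces}
Quotients of cDV singularities also underlie the earlier work \cite{HL22}, \cite{Ji21}, \cite{LL22}. We choose the cover so that it keeps track of the boundary.

\begin{proposition}\label{prp:reduction}
Let $1\le d\le3$ and $m\in\cM_d(I)$. Then either $m\in\cM_{d-1}(D(I))$, or $m=\mld_Q^G(Y,B_Y)$ for data as in Proposition \textup{\ref{prp:formula}(\ref{itm:hypersurface})} with $N=d+1$ and all $r_j\in I\cup\{1\}$.
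\end{proposition}

\begin{proof}
Let $E$ compute $m=\mld_P(X,\Delta)$. If its centre on a crepant model with coefficients in $D(I)$ has positive dimension, then slicing gives the first alternative. We assume that this never happens. Passing to a $\bQ$-factorial dlt modification \cite[Theorem 1.34]{Kl13}, we may assume that $X$ is $\bQ$-factorial and klt, and that $\Delta=\sum_{j\ge2}r_jD_j$ with $r_j\in I\cup\{1\}$.

The classes of $K_X$ and the $D_j$ generate a finite subgroup of the class group of $\cO_{X,P}$. Write it as a direct sum of cyclic groups, generated by divisors $L_a$ of orders $n_a$. After shrinking $X$, trivialisations of the $n_aL_a$ define an abelian cover
\begin{align*}
\tilde{X}=\Spec_X\bigoplus_{0\le l_a<n_a}\cO_X\Bigl(\sum_al_aL_a\Bigr)\to X
\end{align*}
which is \'etale in codimension $1$. Let $\tilde{G}$ be its Galois group. The pull-backs of $K_X$ and of the $D_j$ are Cartier, so $\tilde{X}$ is Gorenstein and canonical. The equivariant minimal model program over $\tilde{X}$, started from an equivariant resolution, ends with a crepant terminal model $Y\to\tilde{X}$. It is Gorenstein, so it has only hypersurface singularities by Reid's theorem \cite[Corollary 5.38]{KM98}. Let $B_Y$ be the pull-back of $\Delta$ on $Y$. The quotient of $(Y,B_Y)$ is a crepant model of $(X,\Delta)$ with coefficients in $D(I)$.

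Let $Q\in Y$ be a point above the centre of $E$, and $G$ its stabiliser. Then $m=\mld_Q^G(Y,B_Y)$. The germ $Q\in Y$ is embedded equivariantly in a non-singular germ $A$ of dimension $d+1$. An equation $f_1$ of $Y$ and lifts $f_j$ of equations of the pull-backs of the $D_j$ can be chosen semi-invariant. We discard those which are units.
\end{proof}

\subsection{The ascending chain condition}
For a DCC set $I$ and $d\le3$, Propositions \ref{prp:formula} and \ref{prp:reduction} give
\begin{align*}
\cM_d(I)\subset\cM_{d-1}(D(I))\cup\cQ_{d+1}((I\setminus\{0\})\cup\{1\}).
\end{align*}
By Theorem \ref{thm:quotient} and induction on $d$, the set $\cM_d(I)$ satisfies the ACC.

\begin{proof}[Proof of Conjecture \textup{\ref{cnj:main}(\ref{itm:acc})} for $d\le3$]
The minimal log discrepancy is unchanged when $\fa_j^{r_j}$ is replaced by $r_j/l$ times the divisor of a product of $l\ge r_j$ general members of $\fa_j$. The coefficients of Cartier divisors through a point of an lc pair sum to at most $d$ \cite[Theorem 18.22]{Kl92}. So $r_j\le d$, and we may always take $l=d$. The resulting coefficients lie in a DCC set. Hence the elements of $J$ which occur satisfy both chain conditions, and are finite in number.

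Suppose that infinitely many elements of $I$ occur. Then we have germs $P_i\in(X_i,\Delta_i+r_iD_i)$ with a constant minimal log discrepancy $m\ge0$, such that the $\Delta_i$ have coefficients in a DCC set, $r_i$ is strictly increasing, and $D_i$ is a prime divisor or an effective Cartier divisor through $P_i$.

We may assume that $D_i$ is $\bQ$-Cartier. Indeed, if it is not, take a $\bQ$-factorial dlt modification, remove the strict transform of $r_iD_i$ from its boundary, and run the minimal model program over $X_i$. We obtain a crepant model of $(X_i,\Delta_i+r_iD_i)$ on which the strict transform of $D_i$ is anti-nef over $X_i$. This strict transform contains the fibre over $P_i$ \cite[Lemma 3.39]{KM98}. Replace $P_i$ by a general closed point of the centre of a divisor computing $m$. This adds to $m$ an integer less than $d$, which is constant on a subsequence.

By the ACC for log canonical thresholds \cite[Theorem 1.1]{HMX14}, $r_i$ is less than the threshold of $D_i$ for $(X_i,\Delta_i)$ at $P_i$ when $i$ is large. For $r'_i\in(r_i,r_{i+1})$ close to $r_i$, the pair $(X_i,\Delta_i+r'_iD_i)$ is lc and its minimal log discrepancy lies in $(m-1/i,m)$. This contradicts the ACC obtained above.
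\end{proof}

\subsection{Accumulation points}
\begin{lemma}\label{lem:divisor}
Let $I=D(I)$ and $d\in\{2,3\}$. Let a finite abelian group $G$ act on a klt germ $Q\in Y$ of dimension at most $d$. Let $S$ and $B_j$ be invariant effective Cartier divisors with $Q\in S$, and set $B=\sum_jr_jB_j$ with $r_j\in I$. If $(Y,S+B)$ is lc, then $m=\mld_Q^G(Y,S+B)$ belongs to $\cM_{d-1}(I)$.
\end{lemma}

\begin{proof}
The values $0$ and $1$ belong to $\cM_{d-1}(I)$, and $m=0$ if $Y$ is a curve. If $0<m<1$, then Lemma \ref{lem:adjunction} applies to the quotient.

Suppose that $m>1$. Then $\mld_Q(Y,S+B)>1$ by (\ref{eqn:quotient}). By adjunction, the normalisation $S^\nu$ with its different has minimal log discrepancy greater than $1$ at every point over $Q$. At such a point, $S^\nu$ is therefore a non-singular surface and the different has multiplicity less than $1$, so they form a klt pair. By inversion of adjunction, $(Y,S+B)$ is plt and $S$ is normal at $Q$ \cite[Theorems 4.9, 4.16]{Kl13}. Thus the Cartier divisor $S$ is non-singular, and so is $Y$. Proposition \ref{prp:formula} gives $m=\mld_Q^G(S,B|_S)\in\cM_2(I)$, and $d=3$ in this case.
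\end{proof}

\begin{proof}[Proof of Conjecture \textup{\ref{cnj:main}(\ref{itm:accum})} for $d\le3$]
The set $I$ is closed, satisfies the DCC and contains $\Phi$. Taking products with $(\bA^1,(1-1/n)\cdot0)$, we see that every element of $\cM_{d-1}(I)$ is an accumulation point of $\cM_d(I)$.

We prove the converse by induction on $d$, the case $d=1$ being clear. The induction hypothesis shows that $\cM_{d-1}(I)$ is closed. Let $m$ be an accumulation point of $\cM_d(I)$, which we may assume to be positive. By the ACC, it is the limit of a strictly decreasing sequence of $m_i\in\cM_d(I)$. By Proposition \ref{prp:reduction} and the closedness of $\cM_{d-1}(I)$, we may assume that
\begin{align*}
m_i=\mld_{Q_i}^{G_i}\Bigl(Y_i,\sum_{j=2}^er_{ij}\dv f_{ij}|_{Y_i}\Bigr)
\end{align*}
for klt hypersurfaces $Y_i=\dv f_{i1}$ in non-singular germs of dimension $d+1$. We set $r_{i1}=1$. As in the proof of Theorem \ref{thm:quotient}, we may assume that $e$ is constant and that $r_{ij}$ is non-decreasing in $i$. By the hypothesis on $I$, we may also assume that its limit $r_j$ is $1$ unless it is constant.

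Let $m'_i$ be defined in the same way with the exponents $r_j$. The log canonical threshold of $\sum_{j\ge2}r_j\dv f_{ij}|_{Y_i}$ on $Y_i$ is at least $\min_jr_{ij}/r_j$, which tends to $1$. By \cite[Theorem 1.1]{HMX14}, it is at least $1$ for large $i$, that is, $m'_i\ge0$. By Lemma \ref{lem:finite} and Proposition \ref{prp:formula}(\ref{itm:hypersurface}), $m'_i$ is attained at a point $(\theta,p)$ with $p\in[0,l]^e$ for a fixed $l$. Hence
\begin{align*}
m'_i\le m_i\le m'_i+l\sum_j(r_j-r_{ij}),
\end{align*}
so $m'_i$ converges to $m$. By the ACC, $m'_i\ge m$ for large $i$.

If $m'_i=m$ for some $i$, then $m'_i\ne m_i$, so $r_j\ne r_{ij}$ for some $j\ge2$. This $r_j$ is $1$, and Lemma \ref{lem:divisor} applies to $Y_i$ with $S=\dv f_{ij}|_{Y_i}$. Otherwise, Theorem \ref{thm:limit}(\ref{itm:drop}) expresses $m$ as $\mld_Q^\Gamma(A,\sum_jr_jB_j)$ with $\dim A\le d$ and $Q\in B_1$, and Lemma \ref{lem:divisor} applies to $A$ with $S=B_1$. In both cases, $m\in\cM_{d-1}(I)$.
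\end{proof}

This completes the proof of Theorem \ref{thm:main}. For the corollary, we need to approximate a boundary by isolated singularities.

\begin{lemma}\label{lem:cyclic}
Let $\theta\in\bQ_{>0}^c$, and suppose that $m=|\theta|$ is less than $1$ and is the minimum of $|\theta'|$ over $\theta'\in\bZ^c+\bZ\theta$ with $\theta'>0$. Then $m$ is an accumulation point of the minimal log discrepancies of isolated cyclic quotient singularities of dimension $c+1$.
\end{lemma}

\begin{proof}
Take an integer $a>0$ with $a\theta\in\bZ^c$. For a prime number $n>a$, the singularity of type $\frac{1}{n}(-a\theta,a)$ is isolated. Its minimal log discrepancy is the least sum of the entries of a positive vector in $\bZ^{c+1}+\bZ\frac{a}{n}(-\theta,1)$. Such a vector has the form $(\theta'-\sigma\theta,\sigma)$ with $\sigma>0$ and $0<\theta'\in\bZ^c+\bZ\theta$, and its sum is $|\theta'|+\sigma(1-m)>m$. On the other hand, let $j$ be the least integer such that $\sigma=ja/n-(a-1)$ is positive. Then $\sigma\le a/n$, and $((1-\sigma)\theta,\sigma)$ belongs to the lattice. Its sum $m+\sigma(1-m)$ tends to $m$.
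\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor:main}}]
The accumulation points of $\cM_3(\emptyset)$ lie in $\cM_2(\Phi)$ by Theorem \ref{thm:main}. A $3$-fold with minimal log discrepancy greater than $2$ is non-singular \cite{Am99}, so $2$ is excluded by the ACC.

Conversely, let $m=\mld_P(X,\Delta)\in\cM_2(\Phi)\setminus\{2\}$. The values $0$ and $1$ are the limits for the singularities of types $\frac{1}{n}(1,1,1)$ and $\frac{1}{n}(1,-1,1)$. If $m>1$, then $X$ is non-singular and $m=2-\mult_P\Delta=1+1/n$ with $n\ge2$. Apply Lemma \ref{lem:cyclic} to $\theta=1/n$ and take products with $\bA^1$.

Suppose that $0<m<1$. If $(X,\Delta)$ is not klt, then it is plt, and $m=1/n$ for some $n$ by Lemma \ref{lem:adjunction}. Apply Lemma \ref{lem:cyclic} to $\theta=(\frac{1}{2n},\frac{1}{2n})$. If $(X,\Delta)$ is klt, then, having standard coefficients, it is formally the quotient of $(\bA^2,0)$ by a finite linear group. By (\ref{eqn:quotient}), $m$ is unchanged when this group is replaced by the cyclic inertia group of a divisor computing it. So $m$ is the least sum of the entries of a positive vector $\theta$ in a lattice containing $\bZ^2$, and Lemma \ref{lem:cyclic} applies to this $\theta$.
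\end{proof}

\end{document}
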